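# The sharp range of uniqueness for the Fujita equation in Lebesgue spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniqueness for $u_t=\Delta u+|u|^{p-1}u$ fails in $L^q$ whenever $1\le q<d(p-1)/2$, in every dimension and for every power. It fails even among positive solutions that are classical for $t>0$. This was known below the Joseph–Lundgren exponent. From that exponent on, no radial expanding self-similar solution is unstable, and we construct unstable non-radial ones by lifting shooting profiles from a lower dimension. For Sobolev critical and supercritical powers we also show that the zero datum has a nontrivial solution in $L^q$ if $q<(p+3)/2$, and has none if $q\ge p+1$.

## 1. Introduction

Let $d\ge1$ and $p>1$. Let $\Omega$ be $\mathbb R^d$ or a smooth bounded domain, and consider
$$u_t=\Delta u+|u|^{p-1}u\ \text{ in }\Omega\times(0,T],\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0. \tag{1}$$
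For $1\le q<\infty$, an **$L^q$-solution** is a function $u\in C([0,T];L^q(\Omega))$ with $u(0)=u_0$ that is bounded on $\Omega\times[s,T]$ for every $s>0$ and solves (1) classically for $t>0$. Put
$$\beta=\frac1{p-1},\qquad q_c=\frac{d(p-1)}2,\qquad \kappa=\frac{2(p+1)}{p-1}=4\beta+2,$$
$$p_F=1+\frac2d,\qquad p_S=\frac{d+2}{d-2},\qquad p_{JL}=1+\frac4{d-4-2\sqrt{d-1}},$$
with $p_S=\infty$ for $d\le2$ and $p_{JL}=\infty$ for $d\le10$. Thus $p>p_F$ means $d>2\beta$, and $p<p_S$ means $d<\kappa$.

### Previous results

* If $q>q_c$ or $q=q_c>1$, every $u_0\in L^q$ has a unique local $L^q$-solution (Weissler [W], Brezis–Cazenave [BC]; see [QS, §15]).
* If $p_F<p<p_S$ and $q<q_c$, the zero datum has a positive $L^q$-solution (Haraux–Weissler [HW]; see also Baras [Ba]).
* If $q=q_c=1$, uniqueness fails on $\mathbb R^d$ and on bounded domains (Torebek [T]).
* If $\Omega=\mathbb R^d$, $d\ge3$ and $p_F<p<p_{JL}$, uniqueness fails for each $q<q_c$ for some nonzero datum (Glogić–Hofmanová–Lange–Luongo [GHLL]). These authors also prove that no linearly unstable radial expander exists when $p\ge p_{JL}$, so their construction stops there.

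The examples with data at or near the singular steady state in [GV, SW, HM] also require $p<p_{JL}$. See [FMY] for other examples with singular data, and [FM] for non-unique weak continuation after blow-up.

To my knowledge, two questions have remained open. Does uniqueness of $L^q$-solutions fail for all $q<q_c$ when $p\ge p_{JL}$? Can it fail for the zero datum when $p\ge p_S$? We answer both affirmatively.

### New results

**Theorem A.** Let $p>p_F$. There is a continuous function $\omega\ge0$ on $\mathbb R^d\setminus\{0\}$, homogeneous of degree $-2\beta$, with the following property. Suppose $u_0=\omega(\cdot-x_0)$ on a ball in $\Omega$ centred at $x_0$, and $u_0$ is bounded and integrable outside this ball. Then there are $T>0$ and functions $u_\theta$, $0\le\theta\le1$, such that:

1. each $u_\theta$ is an $L^q$-solution on $[0,T]$ with datum $u_0$, for every $1\le q<q_c$;
2. no two of them coincide on any interval $(0,T')$;
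3. $|u_\theta|\le C+C(t+|x-x_0|^2)^{-\beta}$, and $u_\theta>0$ for $t>0$ if $u_0\ge0$.

Such data are dense in $L^q(\Omega)$ for every $q<q_c$: modify a function in $C_c(\Omega)$ on a small ball. Together with [W, BC, T], Theorem A gives the complete answer to the uniqueness question.

**Corollary.** Let $d\ge1$, $p>1$ and $1\le q<\infty$. Uniqueness of $L^q$-solutions holds for all data in $L^q(\Omega)$ if and only if $q>q_c$ or $q=q_c>1$.

A **profile** on $\mathbb R^k$ is a bounded $C^2$ solution of
$$\Delta U+\tfrac12y\cdot\nabla U+\beta U+|U|^{p-1}U=0.$$
Equivalently, the expander $t^{-\beta}U(x/\sqrt t)$ solves the equation in (1). The top eigenvalue of the linearization at $U$ is
$$\lambda_1(U)=\sup_{0\ne\zeta\in C_c^\infty}\frac{\int\big((\beta+p|U|^{p-1})\zeta^2-|\nabla\zeta|^2\big)e^{|y|^2/4}\,dy}{\int\zeta^2e^{|y|^2/4}\,dy}. \tag{2}$$
Write $\langle y\rangle=(1+|y|^2)^{1/2}$. The main step towards Theorem A is the following.

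**Theorem B.** For every $p>p_F$ there is a profile on $\mathbb R^d$ with $0<U\le C\langle y\rangle^{-2\beta}$ and $\lambda_1(U)>0$. As $t\to0$, $t^{-\beta}U(x/\sqrt t)$ converges almost everywhere to a function $\omega$ that is continuous on $\mathbb R^d\setminus\{0\}$ and homogeneous of degree $-2\beta$. If $p\ge p_S$, then $\lambda_1(U)$ can be made arbitrarily large.

For the zero datum, let $k_0$ be the largest integer with $k_0\le d$ and $k_0<\kappa$. Put $q_0=k_0(p-1)/2$.

**Theorem C.** Let $p>p_F$.

1. Suppose $u_0\in L^1\cap L^\infty(\Omega)$ vanishes on some ball; for example, $u_0=0$. Besides its bounded solution, (1) has an unbounded solution which is an $L^q$-solution for every $1\le q<q_0$. It is positive if $u_0\ge0$.
2. If $q\ge p+1$, the only $L^q$-solution with $u_0=0$ is $u\equiv0$.

If $p<p_S$, then $q_0=q_c$, which is the Haraux–Weissler range. If $p\ge p_S$, then $\kappa-1\le k_0<\kappa$, so
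$$\frac{p+3}2\le q_0<p+1\le q_c .$$
Thus non-uniqueness from zero occurs for all $p>p_F$, but for $p>p_S$ it does not extend up to $q_c$. The two bounds can be arbitrarily close: for $d\ge4$, both $q_0$ and $p+1$ tend to $6$ as $p\uparrow5$. I do not decide uniqueness for the zero datum when $p\ge p_S$ and $q_0\le q<p+1$.

### Method and credit

We start from the shooting analysis of self-similar profiles, due to Haraux–Weissler and developed by Bidaut-Véron [BV] for the $p$-Laplacian. We apply it in an auxiliary dimension $k$ chosen according to $p$. Two devices from [BV] are used directly. Rescaling profiles of large height to the Lane–Emden equation gives very unstable profiles (Lemma 3). The flux function $J$ of [BV, §2.1] gives the uniform estimate needed to lift them to $\mathbb R^d$ (Lemma 4).

The lifting ansatz is a forward analogue of the anisotropic blow-up profile of Merle–Raphaël–Szeftel [MRS]. We correct it with a Levi-type parametrix. The passage from instability to non-uniqueness follows the idea of Jia–Šverák [JS], also used in [GHLL]. Our localization, unlike theirs, needs no smallness of the unstable eigenvalue. Theorem C(1) uses concentration on a sphere, in the spirit of Raphaël [R]. Theorem C(2) uses Levine's concavity argument [L].

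## 2. Preliminaries

### Radial profiles

We use the following classical facts; see [HW, PTW] and the summary in [BV, §1].

**(P1)** For each $a>0$ there is a unique radial profile $\Phi_a$ on $\mathbb R^k$ with $\Phi_a(0)=a$. On compact intervals, $(\Phi_a,\Phi_a')$ depends continuously on $a$. The energy
$$\tfrac12\Phi_a'^2+\tfrac\beta2\Phi_a^2+\tfrac1{p+1}|\Phi_a|^{p+1}$$
decreases to $0$ as $r\to\infty$. The limit $\ell(a)=\lim_{r\to\infty}r^{2\beta}\Phi_a(r)$ exists and is finite.

**(P2)** If $2\beta<k<\kappa$, then for some $a$ we have $\Phi_a>0$ and $\Phi_a(r)=O(r^{2\beta-k}e^{-r^2/4})$ as $r\to\infty$.

**(P3)** If $k\ge\kappa$, then $\Phi_a>0$ and $\ell(a)>0$ for all $a>0$.

We also need the radial solution of $\Delta Q+Q^p=0$ on $\mathbb R^k$ with $Q(0)=1$; see [JL] and [QS, §9].

**(P4)** If $k=\kappa$, then $Q$ is the Aubin–Talenti function. If $k>\kappa$, then $Q>0$ and $r^2Q^{p-1}\to2\beta(k-2-2\beta)$.

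### The linearized flow

Let $\beta<\gamma<k/2$. Let $X$ be the space of continuous functions on $\mathbb R^k$ with finite norm $\|g\|=\sup\langle y\rangle^{2\gamma}|g|$, and let $H=L^2(e^{|y|^2/4}dy)$. Integrals of $X$-valued functions are understood pointwise.

Let $V$ be bounded and uniformly Hölder continuous, with $V\to0$ at infinity. Put
$$L_0=\Delta+\tfrac12y\cdot\nabla+\beta,\qquad L=L_0+V.$$
The operator $L$ is self-adjoint on $H$, bounded above, and has compact resolvent [EK]. Denote its eigenvalues by $\lambda_1>\lambda_2\ge\dots\to-\infty$ and its orthonormal eigenfunctions by $\phi_j$, with $\phi_1>0$.

The free flow is
$$(e^{\tau L_0}g)(y)=e^{\beta\tau}\big(e^{(e^\tau-1)\Delta}g\big)(e^{\tau/2}y).$$
The flow $e^{\tau L}$ is given, on both $X$ and $H$, by the iterated Duhamel formula. In particular $|e^{\tau L}g|\le e^{\tau\|V\|_\infty}e^{\tau L_0}|g|$.

Since $2\gamma<k$, we have $e^{s\Delta}|\cdot|^{-2\gamma}\asymp(s+|x|^2)^{-\gamma}$. Hence $e^{s\Delta}\langle\cdot\rangle^{-2\gamma}\le C(1+s+|x|^2)^{-\gamma}$, and
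$$\|e^{\tau L}g\|\le Ce^{(\beta-\gamma+\|V\|_\infty)\tau}\|g\|. \tag{3}$$
The Cauchy–Schwarz inequality in the kernel formula gives
$$|e^{L}g(y)|\le Ce^{-c|y|^2}\|g\|_H. \tag{4}$$
By (4) and interior estimates, each $\phi_j$ and its derivatives of order at most two decay faster than any power.

**Lemma 1.** Suppose $\mu>\beta-\gamma$ is not an eigenvalue. There are $\delta\in(0,1]$ and bounded linear functionals $c_j$ on $X$ such that $\Pi g:=g-\sum_{\lambda_j>\mu}c_j(g)\phi_j$ satisfies
$$\|e^{\tau L}\Pi g\|\le Ce^{(\mu-\delta)\tau}\|g\|\qquad(\tau\ge0).$$
The $c_j$ are continuous under pointwise convergence of bounded sequences in $X$. If $V$ is radial, the same holds within radial functions, counting only radial eigenvalues.

*Proof.* Choose $\delta\in(0,1]$ so that $b=\mu-2\delta>\beta-\gamma$ and $[b,\mu]$ contains no eigenvalue. With a radial cutoff, write $V=V_1+V_2$, where $V_1$ has compact support and $\|V_2\|_\infty\le b-\beta+\gamma$.

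By (3), $T(\tau)=e^{\tau(L_0+V_2)}$ has norm at most $Ce^{b\tau}$ on $X$. Thus $h(s)=V_1T(s)g$ satisfies $\|h(s)\|+\|h(s)\|_H\le Ce^{bs}\|g\|$, and
$$e^{\tau L}g=T(\tau)g+\int_0^\tau e^{(\tau-s)L}h(s)\,ds.$$
Decompose $h=\sum_{\lambda_j>\mu}h_j\phi_j+h^\perp$ orthogonally in $H$. Then
$$\|e^{\tau L}h^\perp(s)\|\le Ce^{b(\tau+s)}\|g\|.$$
This follows from (3) for $\tau\le1$, and from (4) and the spectral theorem for $\tau\ge1$.

Define $c_j(g)=\int_0^\infty e^{-\lambda_js}h_j(s)\,ds$. Then
$$e^{\tau L}\Pi g=T(\tau)g+\int_0^\tau e^{(\tau-s)L}h^\perp(s)\,ds-\sum_{\lambda_j>\mu}\phi_j\int_\tau^\infty e^{\lambda_j(\tau-s)}h_j(s)\,ds.$$
Its norm is at most $C(1+\tau)e^{b\tau}\|g\|$. The continuity assertion follows by dominated convergence. Every step preserves radial symmetry. ∎

For $\tau_0\le0$, let $Y_\mu$ be the space of continuous functions on $\mathbb R^k\times(-\infty,\tau_0]$ with finite norm $\sup_\tau e^{-\mu\tau}\|w(\tau)\|$.

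**Lemma 2.** For $\mu$ as in Lemma 1, $\partial_\tau-L$ has a linear right inverse $\mathcal G:Y_\mu\to Y_\mu$, in the sense of distributions. Its norm is bounded independently of $\tau_0$.

*Proof.* Apply Lemma 1 to
$$\mathcal GF(\tau)=\int_{-\infty}^\tau e^{(\tau-s)L}\Pi F(s)\,ds-\sum_{\lambda_j>\mu}\phi_j\int_\tau^{\tau_0}e^{\lambda_j(\tau-s)}c_j(F(s))\,ds.\qquad∎$$

Below we use without comment that locally bounded distributional solutions of our semilinear equations are classical.

## 3. Two shooting lemmas

**Lemma 3.** If $k=\kappa$ or $k=\lfloor\kappa\rfloor+1$, then $\lambda_1(\Phi_a)\to\infty$ as $a\to\infty$. In the second case there are arbitrarily large $a$ for which $0$ is not a radial eigenvalue of $L_0+p\Phi_a^{p-1}$.

*Proof.* Put $A=a^{(p-1)/2}$ and $Q_a(x)=a^{-1}\Phi_a(x/A)$. Then
$$\Delta Q_a+A^{-2}\big(\tfrac12x\cdot\nabla Q_a+\beta Q_a\big)+Q_a^p=0,\qquad Q_a(0)=1,$$
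so $Q_a\to Q$ locally uniformly. For fixed $\zeta\in C_c^\infty$, the quotient in (2) at $\zeta(A\,\cdot)$ is therefore
$$A^2\left(\frac{\mathcal Q(\zeta)}{\int\zeta^2}+o(1)\right),\qquad \mathcal Q(\zeta)=\int\big(pQ^{p-1}\zeta^2-|\nabla\zeta|^2\big). \tag{5}$$

If $k=\kappa$, then $\mathcal Q(Q)=(p-1)\int Q^{p+1}>0$. Taking for $\zeta$ a cutoff of $Q$ proves the claim.

Now let $k=\lfloor\kappa\rfloor+1$, so that $4\beta<k-2\le4\beta+1$. By (P4),
$$pr^2Q^{p-1}\to(2\beta+2)(k-2-2\beta)>\frac{(k-2)^2}4,$$
because each factor exceeds $(k-2)/2$. The constant $(k-2)^2/4$ in Hardy's inequality is optimal for radial functions in $C_c^\infty(\mathbb R^k\setminus\{0\})$. By dilation, there are infinitely many radial test functions with disjoint supports and $\mathcal Q>0$.

Let $\lambda_j(a)$ denote the radial eigenvalues. By (5) and the min–max principle, $\lambda_j(a)\to\infty$ for every $j$. These eigenvalues are simple, since a radial eigenfunction is determined by its value at $0$. They are continuous in $a$, since $a\mapsto\Phi_a$ is continuous in the supremum norm. Indeed, (P1) gives continuity on compact intervals, and the decreasing energy controls the tails.

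Given $a_0$, choose $j$ with $\lambda_j(a_0)<0$. The function $\lambda_j+\lambda_{j+1}$ vanishes at some $a>a_0$. There $\lambda_j(a)>0>\lambda_{j+1}(a)$. ∎

The point of the next lemma is its uniformity in $\varepsilon$.

**Lemma 4.** Let $n\ge1$, $\lambda>0$, $0<\varepsilon\le1$ and $S(\rho)=1+\varepsilon^2\rho^2$. Let $g$ be continuous on $[0,\infty)$ with $|g|\le1$. The solution of
$$b''+\Big(\frac{n-1}\rho+\frac\rho2\Big)b'+\frac{\lambda b+g}{S}=0,\qquad b(0)=b'(0)=0, \tag{6}$$
satisfies $|b|+\rho S|b'|\le C(n,\lambda)$. In particular $b(\infty)$ exists.

*Proof.* The problem is equivalent to the linear Volterra equation
$$b'(\rho)=-\int_0^\rho\Big(\frac r\rho\Big)^{n-1}e^{-(\rho^2-r^2)/4}\,\frac{\lambda b(r)+g(r)}{S(r)}\,dr,\qquad b(0)=0,$$
which has a unique global solution. Put $M(\rho)=1+\max_{[0,\rho]}|b|$. For $r\le\rho$ we have $S(\rho)/S(r)\le1+\rho^2-r^2$ and $\rho^2-r^2\ge\rho(\rho-r)$. Hence
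$$|b'(\rho)|\le\frac{CM(\rho)}{S(\rho)}\int_0^\rho e^{-\rho(\rho-r)/8}dr\le\frac{CM(\rho)}{S(\rho)}\min(\rho,\rho^{-1}). \tag{7}$$
Gronwall's inequality gives $M(\rho)\le e^{C\rho}$, uniformly in $\varepsilon$.

For large $\rho$ we use the flux function $J=b+2b'/\rho$. By (6),
$$\frac{\rho S}2J'+\lambda J=-g+(2\lambda-nS)\frac{b'}\rho.$$
By (7), the right side is at most $1+CM(\rho)\rho^{-2}$ in modulus, and $|J-b|\le CM(\rho)\rho^{-2}$. Since $\lambda>0$, for $\rho\ge\rho_0\ge1$ we get
$$|J(\rho)|\le|J(\rho_0)|+\lambda^{-1}\big(1+CM(\rho)\rho_0^{-2}\big).$$
Therefore $M(\rho)\le C(\rho_0)+C'\rho_0^{-2}M(\rho)$, where $C'=C'(n,\lambda)$ and $C(\rho_0)$ is independent of $\varepsilon$. Choosing $\rho_0^2\ge2C'$ bounds $M$. Then (7) bounds $\rho S|b'|$. ∎

## 4. Lifting a profile to a higher dimension

**Proposition 5.** Let $\kappa<k<d$ and $n=d-k$. Let $\Phi=\Phi_a$ be a radial profile on $\mathbb R^k$ such that $0$ is not a radial eigenvalue of $L=L_0+p\Phi^{p-1}$. For $(x,z)\in\mathbb R^k\times\mathbb R^n$ put
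$$U^0_\varepsilon(x,z)=(1+\varepsilon^2|z|^2)^{-\beta}\,\Phi\Big(\frac{x}{\sqrt{1+\varepsilon^2|z|^2}}\Big).$$
For small $\varepsilon>0$ there is a profile $U_\varepsilon$ on $\mathbb R^d$ with
$$|U_\varepsilon-U_\varepsilon^0|\le C\varepsilon^2U_\varepsilon^0.$$
It has an initial trace $\omega$ as in Theorem B, and
$$\liminf_{\varepsilon\to0}\lambda_1(U_\varepsilon)\ge\lambda_1(\Phi)-\frac n2.$$

We do not prescribe the trace $\omega$. It is determined by shooting the unstable modes outward from $z=0$.

*Proof.* All constants are independent of $\varepsilon\in(0,1]$. We use the radial version of Lemma 1 with $\gamma=\beta+1<k/2$ and $\mu=0$. Sums over $j$ run over the positive radial eigenvalues.

**Step 1: the approximate solution.** Let $\bar u(x,s)=s^{-\beta}\Phi(x/\sqrt s)$. By (P3), $\bar u$ extends continuously and positively to $s=0$, $x\ne0$, with the smooth value $\ell(a)|x|^{-2\beta}$. By parabolic regularity it is smooth on $(\mathbb R^k\times[0,\infty))\setminus\{(0,0)\}$. Put $\mathcal V=p\bar u^{p-1}$. Homogeneity gives
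$$\bar u\asymp(s+|x|^2)^{-\beta},\qquad|\partial_s^i\bar u|\le C(s+|x|^2)^{-\beta-i}\quad(i=1,2),\qquad|\partial_s\mathcal V|\le Cs^{-2}. \tag{8}$$

Define
$$\sigma=\sigma(z,t)=t+\varepsilon^2|z|^2,\qquad u^0(x,z,t)=\bar u(x,\sigma),\qquad P=\partial_t-\Delta_x-\Delta_z-\mathcal V(x,\sigma).$$
A positive function $u=u^0+\psi$ solves $u_t=\Delta u+u^p$ exactly when
$$P\psi=\Delta_zu^0+N(\psi),\qquad N(\psi)=(u^0+\psi)^p-(u^0)^p-p(u^0)^{p-1}\psi. \tag{9}$$

Put
$$W(x,s)=s^{-\beta}\langle x/\sqrt s\rangle^{-2\gamma}=s\,(s+|x|^2)^{-\beta-1}.$$
For $i=0,1$, let $Z_i$ be the Banach space of continuous functions on $\mathbb R^k\times\mathbb R^n\times(0,\infty)$ that are radial in $x$ and in $z$, satisfy $g(rx,rz,r^2t)=r^{-2\beta-2i}g(x,z,t)$ for $r>0$, and have finite norm
$$\|g\|_{Z_i}=\sup\frac{\sigma^i|g|}{W(x,\sigma)}.$$
For any $h(x,s)$,
$$\Delta_z[h(x,\sigma)]=2n\varepsilon^2\partial_sh+4\varepsilon^4|z|^2\partial_s^2h. \tag{10}$$
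Since $\varepsilon^2|z|^2\le\sigma$, (8) and (10) give $\|\Delta_zu^0\|_{Z_1}\le C\varepsilon^2$.

In Steps 2 and 3 we construct linear operators $\mathcal R:Z_1\to Z_0$ and $\mathcal E:Z_1\to Z_1$ with
$$P\mathcal Rg=g+\mathcal Eg,\qquad\|\mathcal R\|\le C,\qquad\|\mathcal E\|\le C\varepsilon. \tag{11}$$
The identity is in the sense of distributions on $\{t>0\}$.

Any $g\in Z_1$ can be written as $g=\sigma^{-\beta-1}G_\rho(x/\sqrt\sigma)$, where $\rho=|z|/\sqrt t$ and $G_\rho\in X$ is radial with $\|G_\rho\|\le\|g\|_{Z_1}$. Thus
$$g=g^-+\sum_j\frac{g_j(\rho)}\sigma h_j(x,\sigma),$$
where
$$g^-=\sigma^{-\beta-1}(\Pi G_\rho)(x/\sqrt\sigma),\qquad g_j(\rho)=c_j(G_\rho),\qquad h_j(x,s)=s^{-\beta}\phi_j(x/\sqrt s).$$
The $g_j$ are continuous and bounded by $C\|g\|_{Z_1}$. In Steps 2 and 3 we normalize $\|g\|_{Z_1}=1$.

**Step 2: the stable part.** For $z'\in\mathbb R^n$ and $0<s\le t$, write $\sigma_0=\sigma(z',s)$ and $\sigma_1=\sigma(z',t)$. Set
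$$\Psi_{z',s}(x,t)=\sigma_0^{-1}\sigma_1^{-\beta}\Big(e^{\log(\sigma_1/\sigma_0)L}\,\Pi G_{|z'|/\sqrt s}\Big)\Big(\frac x{\sqrt{\sigma_1}}\Big).$$
This function solves $\Psi_t=\Delta_x\Psi+\mathcal V(x,\sigma_1)\Psi$ and equals $g^-(x,z',s)$ at $t=s$. Lemma 1 gives
$$|\Psi_{z',s}(x,t)|\le C\sigma_0^{\delta-1}\sigma_1^{-\delta}W(x,\sigma_1)\le Cs^{\delta-1}t^{-\delta}W(x,\sigma_1). \tag{12}$$
The second inequality uses $\delta\le1$, $\sigma_0\ge s$ and $\sigma_1\ge t$.

Let $\Gamma$ be the heat kernel on $\mathbb R^n$, and define
$$\psi^-(x,z,t)=\int_0^t\!\!\int_{\mathbb R^n}\Gamma(z-z',t-s)\,\Psi_{z',s}(x,t)\,dz'\,ds.$$
Put $D=|z-z'|/\sqrt{t-s}$. The function $\sqrt{\sigma(\cdot,t)}$ is $\varepsilon$-Lipschitz and at least $\sqrt t$. So, with $\sigma=\sigma(z,t)$,
$$(\sigma_1/\sigma)^{\pm1}\le(1+\varepsilon D)^2.$$
Together with (8), this yields
$$\begin{aligned}W(x,\sigma_1)&\le(1+D)^CW(x,\sigma),\\ |\mathcal V(x,\sigma_1)-\mathcal V(x,\sigma)|&\le C|\sigma_1^{-1}-\sigma^{-1}|\le C\varepsilon(1+D)^2\sigma^{-1}.\end{aligned} \tag{13}$$
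The integrals $\int\Gamma(z-z',t-s)(1+D)^C\,dz'$ are finite constants, and $\int_0^ts^{\delta-1}t^{-\delta}ds=1/\delta$. Hence $|\psi^-|\le CW(x,\sigma)$. The function $\psi^-$ is continuous by dominated convergence and has the required symmetries. So $\|\psi^-\|_{Z_0}\le C$.

Duhamel's principle gives
$$P\psi^-=g^-+\int_0^t\!\!\int\Gamma(z-z',t-s)\big(\mathcal V(x,\sigma_1)-\mathcal V(x,\sigma)\big)\Psi_{z',s}(x,t)\,dz'\,ds.$$
By (12) and (13), $\|P\psi^--g^-\|_{Z_1}\le C\varepsilon$.

We also record that
$$\psi^-(x,z,t)\to0\quad\text{as }t\to0,\text{ if }z\ne0. \tag{14}$$
To see this, substitute $s=t\theta$ and $z'=z+\sqrt{t-s}\,\xi$, and use the first bound in (12). The factor $t\sigma_0^{\delta-1}\sigma_1^{-\delta}$ is at most $\theta^{\delta-1}$. It is also at most $t/\sigma_0$, which tends to $0$ for fixed $(\theta,\xi)$. Dominated convergence proves (14).

**Step 3: the unstable part.** Let $b_j$ solve (6) with $\lambda=\lambda_j$ and $g=g_j$. Put $\psi_j=b_j(\rho)h_j(x,\sigma)$. We have
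$$(\partial_s-\Delta_x-\mathcal V)h_j=-\frac{\lambda_j}sh_j.$$
Since $\sigma=tS(\rho)$, equation (6) gives
$$(\partial_t-\Delta_z)\,b_j(\rho)=-\frac1t\Big(b_j''+\Big(\frac{n-1}\rho+\frac\rho2\Big)b_j'\Big)=\frac{\lambda_jb_j+g_j}\sigma.$$
This holds across $z=0$ because $b_j'(0)=0$. Consequently
$$P\psi_j=\frac{g_j}\sigma h_j-4\varepsilon^2\rho b_j'\,\partial_sh_j-b_j\,\Delta_z[h_j(x,\sigma)].$$
The decay of $\phi_j$ gives $|\partial_s^ih_j|\le Cs^{-i}W(x,s)$ for $i=0,1,2$. By Lemma 4 and (10), $\|\psi_j\|_{Z_0}\le C$, and the last two terms have $Z_1$-norm at most $C\varepsilon^2$. Thus $\mathcal Rg=\psi^-+\sum_j\psi_j$ satisfies (11).

**Step 4: the nonlinear problem.** By (8), $W(x,\sigma)\le Cu^0$ and $(u^0)^{p-1}\le C/\sigma$. So functions that are small in $Z_0$ satisfy $|\psi|\le u^0/2$. For two such functions,
$$|N(\psi)-N(\tilde\psi)|\le C(u^0)^{p-2}(|\psi|+|\tilde\psi|)|\psi-\tilde\psi|,$$
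and hence
$$\|N(\psi)-N(\tilde\psi)\|_{Z_1}\le C\big(\|\psi\|_{Z_0}+\|\tilde\psi\|_{Z_0}\big)\|\psi-\tilde\psi\|_{Z_0}.$$
For a suitable $C_1$ and small $\varepsilon$, the map
$$g\mapsto\Delta_zu^0-\mathcal Eg+N(\mathcal Rg)$$
is therefore a contraction of the ball of radius $C_1\varepsilon^2$ in $Z_1$. At its fixed point, $\psi=\mathcal Rg$ solves (9). So $u=u^0+\psi$ is a positive self-similar solution with $|u-u^0|\le C\varepsilon^2u^0$. Set $U_\varepsilon=u(\cdot,1)$.

By (14) and Lemma 4, for $z\ne0$,
$$\lim_{t\to0}u(x,z,t)=\bar u(x,\varepsilon^2|z|^2)+\sum_jb_j(\infty)\,h_j(x,\varepsilon^2|z|^2)=:\omega(x,z).$$
This function is homogeneous of degree $-2\beta$. It extends continuously to $z=0$, $x\ne0$, with value $\ell(a)|x|^{-2\beta}$.

**Step 5: instability.** Consider the operator $L_0+p\Phi^{p-1}(x)$ on $\mathbb R^d$. It has the eigenfunction $\phi_1(x)e^{-|z|^2/4}$, with eigenvalue $\lambda_1(\Phi)-n/2$. Approximate this eigenfunction in the form norm by a fixed $\zeta\in C_c^\infty$. Since $U_\varepsilon\to\Phi(x)$ locally uniformly, inserting $\zeta$ in (2) proves the last assertion. ∎

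**Proof of Theorem B.** If $2\beta<d<\kappa$, take the profile in (P2), with $\omega=0$. It belongs to $H$ and satisfies $(L_0+pU^{p-1})U=(p-1)U^p\in H$. Pairing with $U$ shows $\lambda_1(U)>0$.

If $d=\kappa$ or $d=\lfloor\kappa\rfloor+1$, take $U=\Phi_a$ with $a$ large, and use (P3) and Lemma 3.

In the remaining case, $k=\lfloor\kappa\rfloor+1<d$. Given $\Lambda>0$, Lemma 3 provides a profile $\Phi$ on $\mathbb R^k$ with no zero radial eigenvalue and with $\lambda_1(\Phi)>\Lambda+(d-k)/2$. For a small fixed $\varepsilon$, Proposition 5 gives $\lambda_1(U_\varepsilon)>\Lambda$ and
$$U_\varepsilon\asymp(1+|x|^2+\varepsilon^2|z|^2)^{-\beta}.\qquad∎$$

## 5. Localization

From here through the proof of Theorem C(1), $f(u)$ denotes either $|u|^{p-1}u$ or $|u|^p$. All constructions work for both choices.

When $u_0\ge0$ we choose $f(u)=|u|^p$. Let $e^{t\Delta_\Omega}$ be the Dirichlet heat semigroup. Any resulting $L^q$-solution satisfies $u(t)\ge e^{(t-s)\Delta_\Omega}u(s)$. Letting $s\to0$ gives $u\ge0$, so $u$ solves (1). Our solutions will be nonzero at all small times, hence positive by the strong maximum principle.

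**Lemma 6.** Let $\Sigma\subset O\Subset\Omega$, with $\Sigma$ compact and $O$ open. Write $d_\Sigma=\operatorname{dist}(\cdot,\Sigma)$. Let $v$ solve $v_t=\Delta v+f(v)$ classically in $O\times(0,T_0]$, with
$$|v|\le C_0(t+d_\Sigma^2)^{-\beta}.$$
Let $\chi\in C_c^\infty(O)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $\Sigma$. Let $h\in L^1\cap L^\infty(\Omega)$ vanish near $\Sigma$.

For every sufficiently large $m$ there are $T>0$ and a bounded function $w$ such that:

* $u=\chi v+w$ solves $u_t=\Delta u+f(u)$ classically in $\Omega\times(0,T]$, with zero boundary values;
* $w\in C([0,T];L^r(\Omega))$ for all $1\le r<\infty$, and $w(0)=h$;
* $|w|\le Ct^m$ near $\Sigma$.

The constants and $T$ depend on $v$ only through $C_0$ and $T_0$.

*Proof.* Fix $\eta>0$ such that $\chi=1$ and $h=0$ on $\{d_\Sigma<3\eta\}$. We solve
$$w(t)=e^{t\Delta_\Omega}h+\int_0^te^{(t-s)\Delta_\Omega}\big[f(\chi v+w)-f(\chi v)+F\big]ds, \tag{15}$$
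where
$$F=f(\chi v)-\chi f(v)+2\nabla\chi\cdot\nabla v+v\Delta\chi.$$
The function $F$ is supported in $\operatorname{supp}\chi\cap\{d_\Sigma\ge3\eta\}$. Interior gradient estimates give $|F|\le Ct^{-1/2}$.

Using the heat semigroup on $\mathbb R^d$, which dominates $e^{t\Delta_\Omega}$, put
$$\Theta(t)=e^{t\Delta}\mathbf 1_{\{d_\Sigma\ge2\eta\}},\qquad Z=t^m+\Theta.$$
For $T\le1$ small, depending on $m$, and $t\le T$, we have $\Theta\ge1/2$ on $\{d_\Sigma\ge3\eta\}$ and $\Theta\le t^m$ on $\{d_\Sigma\le\eta\}$.

Let $R=2\|h\|_\infty+2$. We work in the set $|w|\le RZ$, with norm $\sup|w|/Z$. On this set $|w|\le2R$. Since $\beta(p-1)=1$,
$$|f(\chi v+w)-f(\chi v+\tilde w)|\le\Big(\frac Kt\mathbf 1_{\{d_\Sigma\le\eta\}}+K\Big)|w-\tilde w|,$$
with $K$ independent of $m$ and $T$. If $m\ge8K$ and $KT\le1/4$, then
$$\int_0^te^{(t-s)\Delta}\Big[\Big(\frac Ks\mathbf 1_{\{d_\Sigma\le\eta\}}+K\Big)Z(s)\Big]ds\le\frac{2K}mt^m+KtZ(t)\le\frac12Z(t).$$
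Moreover $|e^{t\Delta_\Omega}h|\le\|h\|_\infty\Theta(t)$. Since $|F(s)|\le Cs^{-1/2}\Theta(s)$, the contribution of $F$ to (15) is at most $C\sqrt t\,\Theta(t)\le\Theta(t)$ for small $T$.

The right side of (15) thus maps our set to itself and contracts by a factor $1/2$. Its fixed point satisfies $|w|\le2Rt^m$ on $\{d_\Sigma\le\eta\}$.

The bracket in (15) is bounded by $Cs^{-1/2}$ in $L^\infty$ and by $Cs^{-1/2}+K\|w(s)\|_1$ in $L^1$. By induction, the Picard iterates starting from $0$ satisfy $\|w(t)\|_1\le C'e^{Kt}$, and so does their limit. The bracket therefore lies in $L^1(0,T;L^r)$ for all $r$. This gives $w\in C([0,T];L^r)$ for $r<\infty$. Regularity for $t>0$ is standard. ∎

## 6. Proof of Theorem A

Take $U$ and $\omega$ from Theorem B. Apply Section 2 with $k=d$, any $\gamma\in(\beta,d/2)$, and $V=pU^{p-1}$. This potential is uniformly Hölder continuous, because interior parabolic estimates bound $\nabla U$. Let $\lambda=\lambda_1(U)>0$ and $\alpha=\min(1,p-1)$.

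The function
$$v(x,t)=t^{-\beta}(U+w)(x/\sqrt t,\log t)$$
solves $v_t=\Delta v+f(v)$ if
$$w_\tau=Lw+\mathcal N(w),\qquad\mathcal N(w)=f(U+w)-f(U)-Vw.$$
Since $f'$ is locally $\alpha$-Hölder, on bounded subsets of $X$ we have
$$\|\mathcal N(w)-\mathcal N(\tilde w)\|\le C(\|w\|+\|\tilde w\|)^\alpha\|w-\tilde w\|. \tag{16}$$

Let $\mu=(1+\alpha/2)\lambda$, which exceeds every eigenvalue. For $\theta\in[0,1]$ consider
$$\xi\mapsto\mathcal G\mathcal N(\theta e^{\lambda\tau}\phi_1+\xi)$$
on the unit ball of $Y_\mu$. By Lemma 2 and (16), its values have norm at most $Ce^{\alpha\lambda\tau_0/2}$, and its Lipschitz constant is at most $Ce^{\alpha\lambda\tau_0}$. For $\tau_0$ sufficiently negative, independently of $\theta$, it has a fixed point $\xi_\theta$.

Taking $w=\theta e^{\lambda\tau}\phi_1+\xi_\theta$, we obtain solutions $v_\theta$ on $\mathbb R^d\times(0,e^{\tau_0}]$ with
$$|v_\theta-t^{-\beta}U(x/\sqrt t)|\le Ct^\lambda(t+|x|^2)^{-\beta}$$
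and
$$t^\beta v_\theta(0,t)=U(0)+\theta\phi_1(0)t^\lambda+O(t^\mu). \tag{17}$$
In particular $|v_\theta|\le C(t+|x|^2)^{-\beta}$, and $v_\theta(t)\to\omega$ almost everywhere. If $q<q_c$, then $2\beta q<d$. By dominated convergence, $v_\theta(t)\to\omega$ in $L^q_{\rm loc}$.

Translate so that $x_0=0$. Apply Lemma 6 with $\Sigma=\{0\}$, with $O$ a small ball on which $u_0=\omega$, with $h=(1-\chi)u_0$, and with a large $m>\lambda$. This gives solutions $u_\theta$ on a common time interval. Each is an $L^q$-solution with datum $\chi\omega+h=u_0$, for every $q<q_c$.

Since $u_\theta(0,t)=v_\theta(0,t)+O(t^m)$, (17) gives
$$\lim_{t\to0}t^{-\lambda}\big(t^\beta u_\theta(0,t)-U(0)\big)=\theta\phi_1(0).$$
As $\phi_1(0)>0$, the solutions are distinct on every interval $(0,T')$. The pointwise bound follows from Lemma 6. Positivity follows from the start of Section 5. ∎

## 7. Proof of Theorem C

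### Part (1): concentration on a sphere

Write $k=k_0$. Then $2\beta<k<\kappa$, because $d>2\beta$ and $\kappa-1>2\beta$. Let $\Phi$ be the rapidly decaying profile on $\mathbb R^k$ from (P2), and fix $\gamma\in(\beta,k/2)$.

We first construct a solution $v$ of $v_t=\Delta v+f(v)$ near a compact submanifold $\Sigma\subset\mathbb R^d$ of codimension $k$, such that
$$|v|\le Ct^{\gamma-\beta}(t+d_\Sigma^2)^{-\gamma},\qquad t^\beta v\to\Phi(0)\ \text{ on }\Sigma\text{ as }t\to0. \tag{18}$$
If $k=d$, take $\Sigma=\{0\}$ and $v=t^{-\beta}\Phi(x/\sqrt t)$.

Otherwise let $n=d-k\ge1$. Write points of $\mathbb R^d$ as $(x',z)\in\mathbb R^{k-1}\times\mathbb R^{n+1}$, and put
$$r=|z|,\qquad\xi=(x',r-1)\in\mathbb R^k,\qquad\Sigma=\{\xi=0\},\qquad O=\{|\xi|<1/2\}.$$
Then $\Sigma$ is an $n$-sphere and $d_\Sigma=|\xi|$. For $v=r^{-n/2}\tilde v(\xi,t)$, the equation in $O$ becomes
$$\tilde v_t=\Delta_\xi\tilde v+A(\xi)\tilde v+B(\xi)f(\tilde v),\qquad A=-\frac{n(n-2)}{4r^2},\quad B=r^{-n(p-1)/2}.$$
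Extend $A$ and $B$ from $|\xi|\le1/2$ to bounded smooth functions on $\mathbb R^k$ with bounded gradients. Note that $B(0)=1$.

Set $\tilde v=t^{-\beta}(\Phi+w)(y,\tau)$, where $y=\xi/\sqrt t$ and $\tau=\log t$. Let $V=p\Phi^{p-1}$, and define $\mathcal N$ as in Section 6 with $\Phi$ in place of $U$. We must solve $w_\tau-Lw=\mathcal F(w)$, where
$$\mathcal F(w)=e^\tau A\,(\Phi+w)+(B-1)(\Phi^p+Vw)+B\,\mathcal N(w),$$
and $A,B$ are evaluated at $e^{\tau/2}y$.

Choose $\mu\in(0,1/2)$ that is not an eigenvalue of $L$. We have $|B-1|\le Ce^{\tau/2}|y|$, while $|y|\Phi^p\in X$ and $|y|V$ is bounded. By (16), on the unit ball of $Y_\mu$,
$$\|\mathcal F(w)(\tau)\|\le C\big(e^{\tau/2}+e^{(1+\alpha)\mu\tau}\big),$$
$$\|\mathcal F(w)(\tau)-\mathcal F(\tilde w)(\tau)\|\le C\big(e^{\tau/2}+e^{\alpha\mu\tau}\big)\|w(\tau)-\tilde w(\tau)\|.$$
By Lemma 2, $\mathcal G\mathcal F$ is a contraction of this ball when $\tau_0$ is sufficiently negative. Its fixed point gives (18).

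By (18), $|v|\le C(t+d_\Sigma^2)^{-\beta}$, and $v(t)\to0$ pointwise off $\Sigma$. If $q<q_0$, then $2\beta q<k$, so $d_\Sigma^{-2\beta q}$ is integrable near $\Sigma$. Hence $v(t)\to0$ in $L^q$ there.

By translation and the scaling $v\mapsto\nu^{2\beta}v(\nu x,\nu^2t)$, we may place $\Sigma$ and its neighbourhood inside a ball on which $u_0$ vanishes. Lemma 6 with $h=u_0$ gives an $L^q$-solution with datum $u_0$ for all $q<q_0$. It is unbounded, since $t^\beta u\to\Phi(0)>0$ on $\Sigma$. Positivity for $u_0\ge0$ follows as before. ∎

### Part (2): uniqueness for $q\ge p+1$

Let $u$ be an $L^q$-solution with $u(0)=0$. We first show that $u\in C([0,T];L^r)$ for all $r\in[1,q]$.

Suppose this holds for some $r\ge p$. Then $|u|^{p-1}u\in C([0,T];L^{r/p})$. Letting the initial time tend to $0$ in Duhamel's formula gives
$$u(t)=\int_0^te^{(t-s)\Delta_\Omega}|u|^{p-1}u(s)\,ds,$$
so $u\in C([0,T];L^{r/p})$. Start from $r=q$ and iterate until the exponent is below $p$. Interpolation gives the exponent $p$, one more step gives the exponent $1$, and interpolation gives all of $[1,q]$.

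In particular $u(t)\to0$ in $L^2\cap L^{p+1}$. For positive times $u$ is bounded, so standard regularity gives $u\in C((0,T];H^2\cap H_0^1)\cap C^1((0,T];L^2)$. With
$$E=\tfrac12\|\nabla u\|_2^2-\tfrac1{p+1}\|u\|_{p+1}^{p+1},$$
we have
$$E'=-\|u_t\|_2^2,\qquad\frac12\frac d{dt}\|u\|_2^2=-\|\nabla u\|_2^2+\|u\|_{p+1}^{p+1}.$$
The second identity yields
$$\int_0^t\|\nabla u\|_2^2\,ds\le\int_0^t\|u\|_{p+1}^{p+1}\,ds=o(t).$$
So $E(t_i)\to0$ along some sequence $t_i\to0$. It follows that $E(t)=-D(t)$, where $D(t)=\int_0^t\|u_t\|_2^2\,ds<\infty$.

Let $I(t)=\int_0^t\|u\|_2^2\,ds$. Then
$$I'=2\int_0^t\!\!\int_\Omega uu_t\le2\sqrt{ID},\qquad I''=-2(p+1)E+(p-1)\|\nabla u\|_2^2\ge2(p+1)D.$$
Therefore $II''\ge\frac{p+1}2(I')^2$, and $I^{-(p-1)/2}$ is concave wherever $I>0$.

Suppose $u\not\equiv0$, and let $t_*=\sup\{t:I(t)=0\}<T$. Then $I^{-(p-1)/2}$ is finite and concave on $(t_*,T)$, and tends to $+\infty$ as $t\downarrow t_*$. This is impossible, because a concave function lies below its tangent lines. ∎
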